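\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bk}{\Bbbk}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
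\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}

\begin{document}

\title{Split normal bundles and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth connected subvariety of $\PP^n_\C$ of dimension at least two, whose normal bundle is a direct sum of line bundles, is a complete intersection. No bound on the codimension is needed. For curves this fails, even when the summands are powers of the hyperplane bundle. We also prove that an ideal of finite projective dimension with free normal module is generated by a regular sequence.
\end{abstract}

\maketitle

\section*{Introduction}

Kotov, Laurent-Gengoux and Salnikov \cite{KLS} show that a $\Z$-graded $Q$-manifold of Koszul--Tate type is governed by what it induces on the zero locus of its curvature. Their method is to extend data from the zero locus one step of a filtration at a time, each obstruction lying in a cohomology group that vanishes. A similar step-by-step extension appears below, in a question of projective geometry.

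A smooth complete intersection $Y\subset\PP^n$ is the zero locus of a section $\kappa$ of $E=\bigoplus_i\cO(d_i)$. This section is the curvature of the Koszul complex, and its linearization along $Y$ identifies the normal bundle with $E|_Y$. The converse is a classical question, related to Hartshorne's conjecture \cite{Ha74}: \emph{is a smooth subvariety of $\PP^n_\C$ whose normal bundle is a direct sum of line bundles a complete intersection?} Faltings \cite{Fa} proved that it is when the codimension is small compared with the dimension, and Basili and Peskine \cite{BP} proved it for surfaces in $\PP^4$. To our knowledge the question has remained open in large codimension. We show that \emph{the answer is yes as soon as $\dim Y\geq 2$, in every codimension} (Theorem~\ref{thm:main}).

Section~\ref{sec:prel} collects the definitions and the quoted results; the estimates on projective systems that go with them are in Appendix~\ref{sec:app}. Section~\ref{sec:local} treats the local form of the question. By extending normal vectors to vector fields on a Koszul--Tate resolution, we show that an ideal of finite projective dimension with free normal module is generated by a regular sequence. This proves a conjecture of Vasconcelos \cite{V85} when the quotient ring has depth at most two.

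In Section~\ref{sec:curv} we rebuild the curvature $\kappa$ from its linearization, one component at a time, when the normal bundle is made of powers of $\cO_Y(1)$. Each component is first obtained as a formal section along $Y$. The main new step is to prove that it is a polynomial: we count formal sections, and find that those which might not be polynomials are too few to exist.

Finally, in Section~\ref{sec:split} we show that line bundles that split the normal bundle are always powers of $\cO_Y(1)$, which gives the main theorem. We then show by examples that its hypotheses cannot be relaxed. One of them is a smooth curve of degree $27$ in $\PP^3$ with normal bundle $\cO(4)\oplus\cO(4)$.

\section{Notation and preliminaries}\label{sec:prel}

\subsection{Koszul--Tate resolutions and their curvature}

Let $P$ be a noetherian commutative ring, $I\subset P$ a proper ideal, and $S=P/I$.

\begin{deff}
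A \emph{Koszul--Tate resolution} of $I$ is a free strictly graded-commutative $P$-algebra $A=\bigoplus_{j\geq0}A_j$, with $A_0=P$, equipped with a $P$-linear derivation $\delta\colon A_j\to A_{j-1}$ such that $\delta^2=0$, $H_0(A)=S$ and $H_j(A)=0$ for $j>0$. Its \emph{curvature} is the map $\delta\colon A_1\to P$. A \emph{vertical vector field} is a $P$-linear graded derivation of $A$.
\end{deff}

The index $j$ is what \cite{KLS} calls the negative degree. Such resolutions always exist \cite[\S2.1]{Av}. They are free resolutions of the $P$-module $S$, and $\Spec S$ is the zero locus of the curvature. If $I$ is generated by a regular sequence, the Koszul complex is one of them.

\begin{deff}
The \emph{conormal module} of $I$ is $M=I/I^2$. Its \emph{normal module} is $N=\Hom_S(M,S)=\Hom_P(I,S)$.
\end{deff}

We use the following facts about a noetherian local ring $P$. For the first three, see \cite[Chapter 1]{BH}.
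\begin{enumerate}
\item[(F1)] A non-zero finitely generated module $T$ of finite projective dimension has projective dimension $\depth P-\depth T$.
\item[(F2)] A non-zero ideal of finite projective dimension contains a non-zero-divisor.
\item[(F3)] $\depth P\leq\grade I+\dim P/I$ for every proper ideal $I$.
\item[(F4)] Every noetherian local ring $(S,\fm)$ has a big Cohen--Macaulay module $B$ (Hochster \cite{Ho}, Andr\'e \cite{An}). It satisfies $\fm B\neq B$ and $H^i_\fm(B)=0$ for $i<\dim S$.
\end{enumerate}

\subsection{Normal bundles}

Let $\bk$ be an algebraically closed field. Throughout, $Y\subset\PP^n=\PP^n_\bk$ is a smooth connected closed subvariety of dimension $m\geq1$ and codimension $c\geq1$, with ideal sheaf $\cI$. We write $\cC=\cI/\cI^2$ for its conormal bundle and $N_Y=\cC^*$ for its normal bundle. There are exact sequences
\begin{gather}
0\to\cC\to\Omega^1_{\PP^n}|_Y\to\Omega^1_Y\to0,\label{eq:conormal}\\
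0\to\Omega^1_{\PP^n}|_Y\to\cO_Y(-1)^{n+1}\to\cO_Y\to0.\label{eq:euler}
\end{gather}
We call $Y$ a \emph{complete intersection} if its homogeneous ideal is generated by $c$ forms.

\begin{rem}\label{rem:ample}
By \eqref{eq:conormal} and \eqref{eq:euler}, $N_Y(-1)$ is globally generated. So if a line bundle $L$ is a quotient of $N_Y$, then $L(-1)$ is globally generated and $L$ is ample. $\square$
\end{rem}

When $\bk=\C$ and $m\geq2$, Kodaira's vanishing theorem gives $H^1(Y,L^{-1})=0$ for every ample line bundle $L$.

\subsection{Formal neighborhoods}

Let $X\subset\PP^n$ be a closed subscheme that contains $Y$ and is smooth at every point of $Y$. Let $\cJ\subset\cO_X$ be the ideal of $Y$ and $\cC_X=\cJ/\cJ^2$, so that $\cJ^r/\cJ^{r+1}=\Sym^r\cC_X$. We denote by $\wh X$ the formal completion of $X$ along $Y$.

\begin{deff}
The \emph{ring of formal sections} of $X$ along $Y$ is
$$\wh R(X)=\bigoplus_{k\in\Z}H^0\big(\wh X,\cO_{\wh X}(k)\big).$$
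The \emph{linearization} of a formal section of degree $k$ that vanishes on $Y$ is its class in $H^0(Y,\cC_X(k))$.
\end{deff}

\begin{rem}\label{rem:domain}
A non-zero section of a line bundle $\cL$ on $\wh X$ has a non-zero leading term in some $H^0(Y,\Sym^r\cC_X\otimes\cL|_Y)$. As $Y$ is integral, a product of leading terms is non-zero. Hence so is a product of non-zero sections, and $\wh R(X)$ is a domain. $\square$
\end{rem}

\begin{theorem}[Hironaka--Matsumura {\cite[Theorem 3.3]{HM}}]\label{thm:HM}
Every formal meromorphic function on the completion of $\PP^n$ along a connected closed subset of positive dimension is a rational function.
\end{theorem}

\begin{cor}\label{cor:HM}
One has $\wh R(\PP^n)=\bk[x_0,\dots,x_n]$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:HM}, a formal section of $\cO(k)$ is a rational section. It is regular at each point of $Y$, because the completion of a local ring is faithfully flat. Every hypersurface meets $Y$, so this section has no poles.
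\end{proof}

\section{Vector fields on Koszul--Tate resolutions and free normal modules}\label{sec:local}

\subsection{Extension of normal vectors}

Fix a Koszul--Tate resolution $(A,\delta)$ of $I\subset P$. For every $S$-module $B$, the complex $A\otimes_PB$ computes $\Tor^P(S,B)$. Since $\Tor_1^P(S,S)=M$, the product of $A$ gives natural maps
$$\mu_j\colon\Lambda^j_SM\otimes_SB\longrightarrow\Tor_j^P(S,B).$$
They are bijective for $j=0,1$. They are bijective for all $j$ when $I$ is generated by a regular sequence, as the Koszul complex shows.

\begin{lemma}\label{lem:extension}
For each $\varphi\in N$ there is an odd vertical vector field $v\colon A_j\to A_{j-1}$ such that $\delta v+v\delta=0$ and $v(a)\equiv\varphi(\delta a)$ modulo $I$ for all $a\in A_1$. The maps $\mu_j$ intertwine the contraction with $\varphi$ and the operator induced by $v$ on $\Tor^P(S,B)$.
\end{lemma}

\begin{proof}
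We define $v$ on the generators $\eta$ of $A$ by recursion on their degree $j$. For $j=1$, let $v(\eta)\in P$ be any lift of $\varphi(\delta\eta)$. For $j\geq2$ we must solve $\delta v(\eta)=-v(\delta\eta)$, whose right-hand side is already defined. If $j=2$, its image in $S$ is $-\varphi(\delta\delta\eta)=0$, so it lies in $I=\delta(A_1)$. If $j>2$, it is a cycle of positive degree, hence a boundary. The last claim is the Leibniz rule for $v$, applied to a product of elements of $A_1$.
\end{proof}

\begin{rem}
This is the analogue, for normal vectors, of the extension of derivations from the zero locus in \cite[Section 3]{KLS}. Such lifts are familiar in local algebra; see \cite{GL,Iy,Br}. $\square$
\end{rem}

\subsection{Ideals with free normal module}

\begin{theorem}\label{thm:local}
Let $P$ be a noetherian local ring and $I$ a proper ideal of finite projective dimension. If the normal module of $I$ is free over $S=P/I$, then $I$ is generated by a regular sequence.
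\end{theorem}

We need one lemma. Its proof is the argument of Vasconcelos \cite{V67}.

\begin{lemma}\label{lem:summand}
Let $P$ be a noetherian local ring and $I$ a proper ideal of finite projective dimension. If $M\simeq S^c\oplus M'$ with $\Hom_S(M',S)=0$, then $I$ is generated by a regular sequence of length $c$.
\end{lemma}

\begin{proof}
We argue by induction on $c$. Let $c=0$, and suppose $I\neq0$. Take a prime $\fp$ associated to $S$. By (F2) we have $I_\fp\neq0$, so $M_\fp$ surjects onto the residue field of $S_\fp$. That field embeds in $S_\fp$, which contradicts $\Hom_S(M,S)=0$.

Let $c>0$. By (F2) and prime avoidance, there is a non-zero-divisor $f\in I$ whose image in $S^c$ is part of a basis. Choose $\varphi\in N$ with $\varphi(f)=1$. It splits the inclusion $S\simeq(f)/fI\subset I/fI$. Hence $I/(f)$ is a direct summand of $I/fI$, and so it has finite projective dimension over $P/(f)$. Its conormal module is isomorphic to $S^{c-1}\oplus M'$, and the induction hypothesis applies.
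\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\varphi_1,\dots,\varphi_c$ be a basis of $N$. It suffices to prove that
\begin{equation}\label{eq:ev}
(\varphi_1,\dots,\varphi_c)\colon M\longrightarrow S^c
\end{equation}
is surjective. Indeed, its kernel $M'$ is then a direct summand on which all of $N$ vanishes, and Lemma~\ref{lem:summand} applies. We may assume $c\geq1$, and we argue by induction on $d=\dim S$.

Suppose first that $\depth S\leq1$. Dualizing a presentation $S^b\to S^a\to M\to0$ gives an exact sequence
\begin{equation}\label{eq:transpose}
0\to N\to S^a\to S^b\to T\to0.
\end{equation}
The module $T$ has finite projective dimension, which is at most $1$ by (F1). So $N$ is a direct summand of $S^a$. The dual map $S^a\to M\to\Hom_S(N,S)$ is therefore surjective, and so is \eqref{eq:ev}.

Suppose now that $\depth S\geq2$. Let $\fm$ be the maximal ideal of $S$ and $U=\Spec S\setminus\{\fm\}$. By induction, $I_\fp$ is generated by a regular sequence for every $\fp\in U$, necessarily of length $c$. Thus \eqref{eq:ev} is an isomorphism over $U$, and $\grade I\leq c$. By (F1) and (F3), the minimal free resolution $F$ of $S$ over $P$ has length
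$$\ell=\depth P-\depth S\leq c+d-2.$$

Take $B$ as in (F4), and put $G=F\otimes_PB$, in cohomological degrees $-\ell,\dots,0$. The terms of $G$ have no local cohomology below degree $d$. Hence $H^i_\fm(G)=0$ for $i<d-\ell$, in particular for $i=-c$ and $i=1-c$. Over $U$, the complex $G$ has no cohomology in degrees below $-c$. Writing a tilde for associated sheaves, we obtain
$$\Tor^P_c(S,B)=H^{-c}(G)\simeq H^{-c}(U,\widetilde G)\simeq\Gamma\big(U,\Tor^P_c(S,B)^\sim\big).$$
Also $B\simeq\Gamma(U,\widetilde B)$, because $d\geq2$.

Let $v_i$ extend $\varphi_i$ as in Lemma~\ref{lem:extension}, and consider
$$\Phi=v_1\circ\dots\circ v_c\colon\Tor_c^P(S,B)\longrightarrow\Tor_0^P(S,B)=B.$$
Over $U$ this is, up to sign, the contraction with $\varphi_1\wedge\dots\wedge\varphi_c$, so it is an isomorphism there. Both modules equal their modules of sections over $U$, so $\Phi$ is bijective. On the other hand, the image of $v_1\colon M\otimes_SB\to B$ is $\varphi_1(M)B$. Since $\fm B\neq B$, we conclude that $\varphi_1(M)\not\subset\fm$.

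This holds for the first element of every basis of $N$. If \eqref{eq:ev} were not surjective modulo $\fm$, some combination of the $\varphi_i$ with a unit coefficient would map $M$ into $\fm$, and it would be such a first element. So \eqref{eq:ev} is surjective by Nakayama's lemma.
\end{proof}

Vasconcelos conjectured \cite[p.~373]{V85} that Theorem~\ref{thm:local} holds when $N$ only has finite projective dimension. Cases with additional hypotheses are treated in \cite{DHM,HMN}. For $M$ in place of $N$, the free case is due to Ferrand and Vasconcelos \cite{Fe,V67}, and the general case to Briggs \cite{Br}.

\begin{cor}\label{cor:vasc}
Let $P$ be a noetherian local ring and $I$ a proper ideal of finite projective dimension. If $N$ has finite projective dimension over $S$ and $\depth S\leq2$, then $I$ is generated by a regular sequence.
\end{cor}

\begin{proof}
By (F1), the module $T$ in \eqref{eq:transpose} has projective dimension at most $2$. So $N$ is free.
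\end{proof}

\begin{cor}\label{cor:projnormal}
Let $\bk$ have any characteristic and let $m\geq1$. If $Y$ is projectively normal and $N_Y\simeq\bigoplus_i\cO_Y(d_i)$, then $Y$ is a complete intersection.
\end{cor}

\begin{proof}
The homogeneous coordinate ring of $Y$ is $S=\bigoplus_kH^0(\cO_Y(k))$. By \eqref{eq:transpose}, the normal module of the homogeneous ideal is then $\bigoplus_kH^0(N_Y(k))$, which is free. Apply Theorem~\ref{thm:local} at the vertex of the cone.
\end{proof}

\section{Rebuilding the curvature from its zero locus}\label{sec:curv}

In this section we replace projective normality by a hypothesis that is automatic over $\C$. The characteristic of $\bk$ is arbitrary.

\begin{theorem}\label{thm:filtered}
Assume that $m\geq2$ and that $H^1(Y,\cO_Y(k))=0$ for all $k<0$. If $N_Y$ has a filtration by subbundles whose successive quotients are $\cO_Y(d_1),\dots,\cO_Y(d_c)$, then $Y$ is a complete intersection of hypersurfaces of degrees $d_1,\dots,d_c$.
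\end{theorem}

These hypotheses are in force for the whole section. The proof rests on four lemmas.

\subsection{Formal equations I: the extension}

\begin{lemma}\label{lem:order}
After reordering, we have $1\leq d_1\leq\dots\leq d_c$, and there are subbundles $0=\cC_0\subset\cC_1\subset\dots\subset\cC_c=\cC$ with $\cC_i/\cC_{i-1}\simeq\cO_Y(-d_i)$.
\end{lemma}

\begin{proof}
Dualize the given filtration. If $d_i>d_{i+1}$, the extension $\cC_{i+1}/\cC_{i-1}$ has its class in $H^1(\cO_Y(d_{i+1}-d_i))=0$, so the two quotients can be exchanged. Finitely many exchanges put the $d_i$ in increasing order. Then $\cO_Y(d_1)$ is a quotient of $N_Y$, so $d_1\geq1$ by Remark~\ref{rem:ample}.
\end{proof}

\begin{deff}
Let $0\leq j\leq c$. A closed subscheme $X\subset\PP^n$ containing $Y$ is \emph{$j$-adapted} if it is smooth along $Y$ and the surjection $\cC\to\cC_X$ has kernel $\cC_j$.
\end{deff}

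Let $X$ be $j$-adapted, with $j<c$. Then $\Sym^r\cC_X$ has a filtration with successive quotients
\begin{equation}\label{eq:quotients}
\cO_Y(-a\cdot d),\qquad a=(a_{j+1},\dots,a_c)\in\N^{c-j},\qquad\textstyle\sum_ia_i=r,
\end{equation}
where $a\cdot d=\sum_{i>j}a_id_i$.

\begin{lemma}\label{lem:lift}
Let $X$ be $j$-adapted, with $j<c$. Every section of $\cC_X(d_{j+1})$ is the linearization of an element of $\wh R(X)$ of degree $d_{j+1}$.
\end{lemma}

\begin{proof}
We extend the section along the $\cJ$-adic filtration, as in Proposition~\ref{prop:app}(3). The obstruction at step $r\geq2$ lies in $H^1(Y,(\Sym^r\cC_X)(d_{j+1}))$. For $a$ as in \eqref{eq:quotients},
$$d_{j+1}-a\cdot d\leq(1-r)\,d_{j+1}<0.$$
So all these groups vanish.
\end{proof}

\begin{rem}
Only the equation of lowest degree is unobstructed. This is why the equations are constructed one at a time, each on the zero locus of the previous ones. Theorem~\ref{thm:HM} does not apply to these intermediate schemes, so another argument is needed to see that their formal sections are polynomials. $\square$
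\end{rem}

\subsection{Formal equations II: the algebraization}

\begin{lemma}\label{lem:growth}
Let $X$ be $j$-adapted, with $j<c$. Then, as $k\to+\infty$,
$$\dim H^1\big(\wh X,\cO_{\wh X}(k)\big)=O(k^{c-j-1}).$$
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:app}(1) and \eqref{eq:quotients}, the dimension is at most
$$\sum_{a\in\N^{c-j}}h^1\big(\cO_Y(k-a\cdot d)\big).$$
By hypothesis and Serre vanishing, there is a $t_0\geq0$ such that $h^1(\cO_Y(t))=0$ unless $0\leq t\leq t_0$. So the terms are bounded independently of $k$, and only those with $k-t_0\leq a\cdot d\leq k$ can be non-zero. Since all $d_i\geq1$, there are at most $(t_0+1)(k+1)^{c-j-1}$ of these.
\end{proof}

\begin{lemma}\label{lem:S2}
Let $R$ be a standard graded Cohen--Macaulay $\bk$-algebra of Krull dimension $e\geq3$, which is a graded subalgebra of a graded domain $R'$. If $\dim_\bk(R'/R)_k=O(k^{e-3})$, then $R'=R$.
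\end{lemma}

\begin{proof}
Let $g\in R'$ be homogeneous, and suppose that the ideal $\mathfrak a=\{u\in R\mid ug\in R\}$ is proper. Multiplication by $g$ embeds $R/\mathfrak a$ into $R'/R$, with a shift of degrees. Hence $R/\mathfrak a$ has Krull dimension at most $e-2$. As $R$ is Cohen--Macaulay, $\mathfrak a$ contains a regular sequence $u_1,u_2$. The relation $u_2(u_1g)=u_1(u_2g)$ holds in $R$, so $u_1g=u_1g_0$ for some $g_0\in R$. Since $R'$ is a domain, $g=g_0\in R$. This contradicts $\mathfrak a\neq R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filtered}]
We construct forms $f_1,\dots,f_c$ of degrees $d_1,\dots,d_c$ that vanish on $Y$. Writing
$$R_j=\bk[x_0,\dots,x_n]/(f_1,\dots,f_j),\qquad X_j=\Proj R_j,$$
we require for each $j$ that:
\begin{enumerate}
\item $f_1,\dots,f_j$ is a regular sequence;
\item $X_j$ is $j$-adapted;
\item the natural map $R_j\to\wh R(X_j)$ is bijective.
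\end{enumerate}
For $j=0$ this is Corollary~\ref{cor:HM}. Assume it holds for some $j<c$.

The subbundle $\cC_{j+1}/\cC_j\subset\cC_{X_j}$ gives a nowhere vanishing section of $\cC_{X_j}(d_{j+1})$. By Lemma~\ref{lem:lift} and (3), it is the linearization of a form $f_{j+1}$. This form is non-zero in $R_j$, which is a domain by (3) and Remark~\ref{rem:domain}. So (1) holds for $j+1$. The differential of $f_{j+1}$ on $X_j$ vanishes nowhere along $Y$ and spans $\cC_{j+1}/\cC_j$, so (2) holds as well.

For (3), consider the exact sequences
$$0\to\cO_{\wh X_j}(k-d_{j+1})\xrightarrow{\ f_{j+1}\ }\cO_{\wh X_j}(k)\to\cO_{\wh X_{j+1}}(k)\to0.$$
Taking cohomology and using (3) for $j$, we get exact sequences
$$0\to(R_{j+1})_k\to\wh R(X_{j+1})_k\to H^1\big(\wh X_j,\cO_{\wh X_j}(k-d_{j+1})\big).$$
By (1), the ring $R_{j+1}$ is Cohen--Macaulay of dimension $e=m+c-j\geq3$. By Lemma~\ref{lem:growth}, the last term has dimension $O(k^{c-j-1})$, and
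$$c-j-1=e-m-1\leq e-3$$
because $m\geq2$. Since $\wh R(X_{j+1})$ is a domain, Lemma~\ref{lem:S2} gives (3) for $j+1$.

For $j=c$ we have $\cC_{X_c}=0$, so $\wh X_c=Y$. Condition (3) then says that $R_c\to\bigoplus_kH^0(\cO_Y(k))$ is bijective. In particular, the homogeneous ideal of $Y$ is $(f_1,\dots,f_c)$.
\end{proof}

\begin{rem}
The section $\kappa=(f_1,\dots,f_c)$ is the curvature we were looking for. Formal neighborhoods have long been used for complete intersection criteria \cite{Ha70,Fa}, and bounding formal sections through $\Sym^r\cC$ goes back to Hartshorne \cite{Ha68}. What frees the argument from any bound on $c$ is that property (3) passes from $X_j$ to $X_{j+1}$, by Lemmas~\ref{lem:growth} and~\ref{lem:S2}. $\square$
\end{rem}

\section{Subvarieties whose normal bundle splits}\label{sec:split}

\subsection{Arbitrary line bundles as summands}

From now on $\bk=\C$.

\begin{theorem}\label{thm:main}
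Let $Y\subset\PP^n_\C$ be a smooth connected closed subvariety of dimension at least $2$. Then $N_Y$ is a direct sum of line bundles if and only if $Y$ is a complete intersection.
\end{theorem}

Assume that $m\geq2$ and $\cC=M_1\oplus\dots\oplus M_c$, with line bundles $M_i$. Two lemmas will show that the $M_i$ are powers of $\cO_Y(1)$. Let $h\in H^2(Y,\Q)$ be the hyperplane class, and put
$$\Lambda=\{L\in\Pic Y\mid c_1(L)\in\Q h\}.$$
For $L\in\Lambda$, define $\deg L\in\Q$ by $c_1(L)=(\deg L)\,h$.

\begin{lemma}\label{lem:proportional}
Each $M_i$ belongs to $\Lambda$, and $\deg M_i\leq-1$. The subgroup generated by $\cO_Y(1)$ has finite index in $\Lambda$.
\end{lemma}

\begin{proof}
We first extend $M_i$ to the scheme $Y_1$ defined by $\cI^2$. Write $\cC=M_i\oplus\cC'$, so that
$$\cI^2/\cI^3=\Sym^2\cC=(M_i\otimes\cC)\oplus\Sym^2\cC'.$$
Take the preimage of $M_i$ in the $\cO_{Y_1}$-module $\cI/\cI^3$, and let $\widetilde M_i$ be its quotient by $\Sym^2\cC'$. This is an extension of $M_i$ by $M_i\otimes\cC$. A local lift of a generator of $M_i$ defines a map $\cO_{Y_1}\to\widetilde M_i$, which induces isomorphisms $\cC\to M_i\otimes\cC$ and $\cO_Y\to M_i$. So $\widetilde M_i$ is a line bundle on $Y_1$ that extends $M_i$.

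Since $d(\cI^2)\subset\cI\,\Omega^1_{\PP^n}$, the map $d\log\colon\cO_{Y_1}^*\to\Omega^1_{\PP^n}|_Y$ is well defined. Hence the Chern class of $M_i$ lies in the image of
$$H^1(Y,\Omega^1_{\PP^n}|_Y)\longrightarrow H^1(Y,\Omega^1_Y)\subset H^2(Y,\C).$$
By \eqref{eq:euler} and Kodaira vanishing, the source has dimension at most one. The image contains $h\neq0$, so it is $\C h$. As $c_1(M_i)$ and $h$ are rational classes, $M_i\in\Lambda$. By Remark~\ref{rem:ample}, $M_i^{-1}$ is ample and $\deg M_i\leq-1$.

Kodaira vanishing now gives $H^1(\cC)=0$, and \eqref{eq:euler} gives $H^0(\Omega^1_{\PP^n}|_Y)=0$. So $H^0(\Omega^1_Y)=0$ by \eqref{eq:conormal}, and $H^1(\cO_Y)=0$ by Hodge symmetry. Therefore $\Pic Y$ embeds in $H^2(Y,\Z)$, and $\Lambda$ is finitely generated of rank one.
\end{proof}

\begin{rem}
That a line bundle extending to $Y_1$ is numerically proportional to $\cO_Y(1)$ is an idea from the study of normal bundles on surfaces; see \cite{HH,EGPS}, and \cite{BP} for split normal bundles in $\PP^4$. $\square$
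\end{rem}

\begin{lemma}\label{lem:roots}
The group $\Lambda$ is generated by $\cO_Y(1)$.
\end{lemma}

\begin{proof}
Let $L\in\Lambda$. By Lemma~\ref{lem:proportional}, $L^q\simeq\cO_Y(e)$ for some $q\geq1$ and $e\in\Z$.

\emph{Step 1: $L$ extends to a line bundle $\cL$ on $\wh\PP^n$ with $\cL^q\simeq\cO(e)$.} Trivialize $L$ on an affine cover of $Y$, with transition functions $g_{\alpha\beta}$. Lift the induced trivializations of $\cO_Y(e)$ to $\wh\PP^n$. The transition functions $G_{\alpha\beta}$ of these lifts restrict to $g_{\alpha\beta}^q$. Since $q$ is invertible, Hensel's lemma gives a unique $q$-th root of $G_{\alpha\beta}$ that restricts to $g_{\alpha\beta}$. By uniqueness these roots form a cocycle, which defines $\cL$.

\emph{Step 2: $\cL(k)$ has a non-zero section for large $k$.} An element of $\Lambda$ of negative degree has an ample inverse, so it has $h^0=h^1=0$. Apply Serre's theorems to representatives of the finitely many cosets of $\langle\cO_Y(1)\rangle$ in $\Lambda$. This gives a $t_0\geq0$ such that the elements of degree $>t_0$ have $h^1=0$ and $h^0\geq1$. Only finitely many elements of $\Lambda$ have their degree in $[0,t_0]$, so $h^1$ is bounded on $\Lambda$.

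Put $d_i=-\deg M_i\geq1$. The bundle $\bigoplus_r\Sym^r\cC\otimes L(k)$ is a direct sum of elements of $\Lambda$, one for each $a\in\N^c$, of degree $\deg L+k-a\cdot d$. Finitely many of these degrees are non-negative. Among them, $O(k^{c-1})$ lie in $[0,t_0]$, whereas for some $\varepsilon>0$ and all large $k$, at least $\varepsilon k^c$ exceed $t_0$. By Proposition~\ref{prop:app}(2),
$$\dim H^0\big(\wh\PP^n,\cL(k)\big)\geq\varepsilon k^c-O(k^{c-1}).$$
Fix $k$ such that this is positive, and a non-zero section $s$ of $\cL(k)$.

\emph{Step 3: conclusion.} By Corollary~\ref{cor:HM} and Remark~\ref{rem:domain}, $s^q$ is a non-zero form $g$. Let $p$ be an irreducible factor of $g$, of multiplicity $\nu$. The hypersurface $p=0$ meets $Y$ at some point $y$. Consider the complete local ring of $\PP^n$ at $y$, which is factorial. In this ring $p$ is a square-free non-unit, because the local rings of a variety are analytically reduced. It has no common factor there with any other irreducible form $p'$, because $p=p'=0$ has codimension at least two. So each prime factor of $p$ occurs in $g=s^q$ exactly $\nu$ times, and $q$ divides $\nu$.

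Thus $g=g_0^q$ for some form $g_0$. On an affine open subset of $\wh\PP^n$ where the bundles are trivial, the fraction $s/g_0$ has a unit as its $q$-th power. The ring of this open subset is regular, hence normal, so $s/g_0$ is itself a unit. Therefore $s/g_0$ trivializes $\cL(k-\deg g_0)$. Restricting to $Y$ gives $L\simeq\cO_Y(\deg g_0-k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The normal bundle of a complete intersection splits. Conversely, suppose that $N_Y$ splits. By Lemmas~\ref{lem:proportional} and~\ref{lem:roots}, $N_Y\simeq\bigoplus_i\cO_Y(d_i)$ with integers $d_i$. By Kodaira vanishing, the hypotheses of Theorem~\ref{thm:filtered} hold.
\end{proof}

\subsection{Examples and non-examples}

\begin{example}
In small codimension Theorem~\ref{thm:main} recovers the criterion of Faltings \cite{Fa} for complex submanifolds. For $(m,n)=(2,4)$ it recovers that of Basili and Peskine \cite{BP}. It also covers, for instance, surfaces in $\PP^n$ for every $n$.
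\end{example}

\begin{example}
Theorem~\ref{thm:filtered} allows filtrations and Theorem~\ref{thm:main} allows arbitrary line bundles, but the two cannot be combined. Embed $\PP^1\times\PP^1$ in $\PP^5$ by $\cO(1,2)$. The normal bundle is homogeneous under $SL_2\times SL_2$, and the stabilizer of a point is connected and solvable. So the normal bundle is filtered by line bundles. This non-degenerate surface has codimension $3$ and degree $4<2^3$, so it is not a complete intersection.
\end{example}

The twisted cubic shows that Theorem~\ref{thm:main} is false for curves, since every bundle on $\PP^1$ splits. It stays false if the summands are required to be powers of $\cO_Y(1)$. In particular, projective normality cannot be dropped from Corollary~\ref{cor:projnormal}.

\begin{prop}\label{prop:curve}
There is a smooth connected curve $Y\subset\PP^3_\C$, of degree $27$ and genus $55$, with $N_Y\simeq\cO_Y(4)\oplus\cO_Y(4)$, which is not a complete intersection.
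\end{prop}

\begin{proof}
Let $x_0,\dots,x_3,w$ be coordinates on $\PP^4$, and let $o$ be the point $x=0$. For $i=1,2,3$ put
$$\ell_i=w-x_i,\qquad\Delta_i=\prod_{j\in\{1,2,3\}\setminus\{i\}}\ell_j,\qquad F_i=\int_0^w\Delta_i\,dw.$$
Let $g_1,g_2,g_3$ be general cubic forms in $x_0,\dots,x_3$, and define $Y'\subset\PP^4$ by the three equations $F_i=g_i$. The coefficient of $w^3$ in $F_i$ is $1/3$, so $o\notin Y'$. The cubic forms in $x$ have no common zero outside $o$. By Bertini's theorem, $Y'$ is therefore a smooth curve, and by a dimension count it misses the four planes
$$\{x_1=x_2=x_3\},\qquad\{\ell_i=\ell_j=0\}\quad(i<j).$$
As a complete intersection of three cubics, $Y'$ is connected, of degree $27$ and genus $55$, with $h^0(\cO_{Y'}(1))=5$.

We claim that the projection from $o$ embeds $Y'$ in $\PP^3$. It is an immersion, because the derivatives $\partial_w(F_i-g_i)=\Delta_i$ have no common zero on $Y'$. Suppose that $(x,w)$ and $(x,w')$ both lie on $Y'$. Then every polynomial in the span of the $\Delta_i(x,\cdot)$ has zero integral from $w$ to $w'$. If $x_1,x_2,x_3$ are distinct, this span contains $1$, so $w=w'$. Otherwise exactly two of them agree, say $x_1=x_2\neq x_3$, and the span contains $\ell_1$ and $\ell_1^2$. Then $w-x_1$ and $w'-x_1$ have the same square and the same cube, so again $w=w'$.

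Let $Y\simeq Y'$ be the image. It is not linearly normal, so it is not a complete intersection. The kernel of the differential of the projection is spanned by $\partial_w$, so $N_Y$ is the cokernel of
$$(\Delta_1,\Delta_2,\Delta_3)\colon\cO_Y(1)\longrightarrow N_{Y'}=\cO_Y(3)^3.$$
The map
$$\begin{pmatrix}\ell_1&-\ell_2&0\\0&\ell_2&-\ell_3\end{pmatrix}\colon\cO_Y(3)^3\longrightarrow\cO_Y(4)^2$$
kills $(\Delta_1,\Delta_2,\Delta_3)$. It is surjective, because its maximal minors are the $\pm\Delta_i$. It thus induces a surjection $N_Y\to\cO_Y(4)^2$ between bundles of rank two, which is an isomorphism.
\end{proof}

\section*{Conclusion / perspectives}

The results above say when the linearization of a curvature along its zero locus forces the curvature to exist. Locally, it is enough that the normal module be free (Theorem~\ref{thm:local}). For complex projective manifolds of dimension at least two, it is enough that the normal bundle split (Theorem~\ref{thm:main}). For curves it is not enough (Proposition~\ref{prop:curve}).

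Two questions are left open. In positive characteristic we only treat summands $\cO_Y(d_i)$, and we need either projective normality or the vanishing of $H^1(\cO_Y(k))$ for $k<0$. We do not know whether these restrictions are necessary. Also, Corollary~\ref{cor:vasc} does not reach Vasconcelos' conjecture in depth at least three, where a normal module of finite projective dimension is not automatically free.

\appendix

\section{Projective systems of sheaves}\label{sec:app}

Let $X$, $\cJ$ and $\cC_X$ be as in Section~\ref{sec:prel}, and let $\cL$ be a line bundle on $\wh X$. Put $\cL_r=\cL/\cJ^{r+1}\cL$, with $\cL_{-1}=0$, and $\mathcal G_r=\Sym^r\cC_X\otimes\cL|_Y$. There are exact sequences
\begin{equation}\label{eq:step}
0\to\mathcal G_r\to\cL_r\to\cL_{r-1}\to0\qquad(r\geq0).
\end{equation}
The spaces $H^i(\cL_r)$ are finite-dimensional, so they satisfy the Mittag-Leffler condition. By \cite[$0_{\mathrm{III}}$, 13.3.1] it follows that $H^i(\wh X,\cL)=\varprojlim_rH^i(\cL_r)$.

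\begin{prop}\label{prop:app}
Put $\sigma_i=\sum_{r\geq0}h^i(Y,\mathcal G_r)$.
\begin{enumerate}
\item $\dim H^1(\wh X,\cL)\leq\sigma_1$.
\item If $\sigma_0$ and $\sigma_1$ are finite, then $\dim H^0(\wh X,\cL)\geq\sigma_0-\sigma_1$.
\item If $H^1(\mathcal G_r)=0$ for all $r\geq2$, then every section of $\mathcal G_1\subset\cL_1$ lifts to a section of $\cL$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:step}, $h^1(\cL_r)\leq h^1(\cL_{r-1})+h^1(\mathcal G_r)$. A projective limit of spaces of dimension at most $\sigma_1$ has dimension at most $\sigma_1$, which gives (1).

Similarly, $h^0(\cL_r)\geq h^0(\cL_{r-1})+h^0(\mathcal G_r)-h^1(\mathcal G_r)$. Under the hypothesis of (2), the maps $H^0(\cL_r)\to H^0(\cL_{r-1})$ are bijective for large $r$, and (2) follows by summation. Under the hypothesis of (3), these maps are surjective for all $r\geq2$, so a section of $\cL_1$ lifts to the limit.
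\end{proof}

\end{document}
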